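# Blocking Visibility Requires Superlinearly Many Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** A set $B$ *blocks* a finite set $P$ of points in the plane if it is disjoint from $P$ and meets every open segment between two points of $P$. Equivalently, $P$ is an independent set in the point visibility graph of $P\cup B$.

We prove the Blocking Conjecture: $n$ points in general position cannot be blocked by $O(n)$ points. The same holds whenever $P$ has a bounded number of points on every line, as conjectured by Pór and Wood. Nothing is assumed about the blockers. The best previous lower bound was $(41/13-o(1))n$. The proof cuts a hypothetical counterexample into thin slabs, shows that these can be made projectively rigid, and derives additive structure from rigidity.

It follows that every independent set of positive density in a large point visibility graph contains many collinear points.

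## 1 Introduction

Two points of a finite planar set *see* each other if no point of the set lies strictly between them. This relation defines the *point visibility graph* of the set. Cardinal and Hoffmann [5] showed that such graphs can encode arbitrary systems of polynomial inequalities, so that recognizing them is $\exists\mathbb R$-complete. A simple characterization is therefore unlikely, and one asks instead which structure all large visibility graphs must have.

A basic question of this kind concerns independent sets. In a square grid, the points with two even coordinates are pairwise invisible and make up about a quarter of all points. This example has long lines, and the *blocking problem* asks whether they are necessary. Let $b_\ell(n)$ be the smallest size of a set that blocks some set of $n$ points with at most $\ell$ points on every line. The case $\ell=2$ is that of general position. It was studied by Matoušek [14] and by Dumitrescu, Pach, and Tóth [6]. The *Blocking Conjecture* states that $b_2(n)/n\to\infty$, and Pór and Wood [16] conjectured the same for every fixed $\ell$.

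### 1.1 Our results

We prove both conjectures (Theorem 15): for every $\ell\ge2$,
$$\lim_{n\to\infty} b_\ell(n)/n=\infty .$$
The blockers may be placed anywhere, and any number of them may be collinear. As a consequence, visibility graphs of $N$ points with bounded collinearity have independence number $o(N)$.

The proof uses compactness and gives no explicit rate. In particular, it does not settle Pinchasi's stronger conjecture $b_2(n)=\Omega(n\log n)$, recorded in [16].

### 1.2 Related work and connections

The edges of a triangulation show that $b_2(n)\ge 2n-3$. Dumitrescu, Pach, and Tóth [6] obtained $(25/8-o(1))n$, and Soberón [18] recently improved this to $(41/13-o(1))n$. A construction of Pach [15] gives $b_2(n)\le ne^{O(\sqrt{\log n})}$.

Superlinear bounds were known under additional assumptions. Points in convex position need $\Omega(n\log n)$ blockers [6, 12, 14], and Pach [15] used Freiman's theorem to treat blocking by midpoints. Pór and Wood [16] suggested looking for a version of Freiman's theorem for arbitrary convex combinations. The difficulty is that each segment may be blocked at a different ratio. Most of our proof serves to make these ratios constant, in suitable homogeneous coordinates.

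Blocking is related to the big-line-big-clique conjecture of Kára, Pór, and Wood [10]; see [3, 4, 17] for recent progress on the latter. Pór and Wood observed that superlinearity of $b_\ell$ implies its chromatic version, conjectured by Kára.

Several of our tools are borrowed. The slab estimate is a discrete form of Kaufman's proof of Marstrand's projection theorem [11]. The dimension bound uses the design matrices of Barak, Dvir, Wigderson, and Yehudayoff [2]. The propagation of a cubic along a grid follows Elekes and Szabó [7] and Green and Tao [9]. The final weighting argument is the one in [6, 14].

### 1.3 Outline of the paper

Suppose that linearly many blockers suffice. In Section 2, we show that an asymptotically optimal example contains pieces that are spread like a set of dimension larger than one.

In Section 3, we represent such pieces in a space of the largest possible dimension. They are then rigid, because an infinitesimal motion would provide one more coordinate on a thin slab.

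In Section 4, we deduce that a positive fraction of the blocking triples satisfy the same linear equation. In Section 5, this forces linearly many points onto a conic or a cubic, which is impossible.

### 1.4 Notation

Fix $\ell\ge2$. A *configuration* consists of a finite planar set $P$ with at most $\ell$ points on every line, a finite set $B$ of *blockers* disjoint from $P$, and a set of *triples* $(p,b,q)$. In a triple, $b\in B$ lies strictly between the *ends* $p,q\in P$. Each pair $\{p,q\}$ has at most one triple, and we write $b=b(p,q)$. The configuration is *complete* if every pair has one.

We put $n=|P|$ and $S=P\cup B$. Two points of $S$ lie in at most $\ell$ common triples. The restriction to a convex set keeps every triple whose ends it keeps.

A *model* of a configuration is a map $S\to\mathbb R^d$ under which the three points of each triple remain distinct, with the blocker between the ends. It need not be injective. Points of a model are counted with multiplicity.

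In all sequences, $n\to\infty$. The *empirical measures* give mass $1/n$ to each point of $P$ and of $B$, respectively. Their weak limits, along a subsequence if necessary, are denoted by $\mu_P$ and $\mu_B$.

A sequence of models in $[-1,1]^d$ is *spread* if $|B|=O(n)$, all but $o(n^2)$ pairs have a triple, and the following holds for some $s\in(1,2)$. For every $\varepsilon>0$ there is a $C$ such that, after discarding at most $\varepsilon n$ points of $S$,
$$\text{every ball of radius $r$ contains at most } C(nr^s+1)\text{ points.}\tag{1}$$
In a spread sequence, only $o(n)$ points lie within distance $o(1)$ of any line. In particular, $\mu_P$ and $\mu_B$ vanish on lines.

We write $u\lesssim w$ if $u\le Cw$ for a real constant $C$, and $u\asymp w$ if also $w\lesssim u$.

## 2 Blocking sets of extremal density

Splitting a point set by a line shows that $b_\ell(m+n)\ge b_\ell(m)+b_\ell(n)$. By Fekete's lemma, $b_\ell(n)/n$ tends to a limit $K\in(0,\infty]$. **In Sections 2 to 4 we assume that $K<\infty$.** A sequence of complete configurations is *tight* if $|B|/n\to K$.

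### 2.1 Preliminary observations

**Observation 1.** *For every $\varepsilon>0$ there is a $C$ such that, for every complete configuration and every partition of the plane into $N$ convex cells $Q$,*
$$\sum_Q\bigl||B\cap Q|-K|P\cap Q|\bigr|\le |B|-Kn+\varepsilon n+CN .$$

*Proof.* The differences sum to $|B|-Kn$. Since $B\cap Q$ blocks $P\cap Q$, each is at least $-(\varepsilon|P\cap Q|+C)/2$. ∎

Thus a tight sequence remains tight when restricted to strips containing a positive fraction of $P$. If it lies in a bounded region, then $\mu_B=K\mu_P$.

**Lemma 2.** *Suppose that a tight sequence lies in a bounded region and that $\mu_P$ has no atoms. Then the $x$-marginal of $\mu_P$ is either a point mass or has no atoms.*

*Proof.* Write $\mu=\mu_P$, and take a limit law of a random ordered triple $(p,b,q)$. The pair $(p,q)$ has law $\mu\times\mu$, and the laws of $(p,b)$ and $(q,b)$ are at most $\ell K\mu\times\mu$. Hence $b$ is almost surely strictly between $p$ and $q$. If a Borel set $U$ contains all open segments from $A$ to $A'$, and $\mu(A')>0$, we obtain $\mu(A)\le\ell K\mu(U)$.

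Suppose that $A=\{x=0\}$ and $\{x>0\}$ both have positive mass. Let $\alpha$ be the infimum of the $t$ with $\mu\{0<x<t\}>0$. Taking $A'=U=\{0<x<\alpha+\varepsilon\}$ and letting $\varepsilon\to0$ shows that $\alpha>0$ and $\mu\{x=\alpha\}>0$. Now $A'=\{x=\alpha\}$ and the null set $U=\{0<x<\alpha\}$ give a contradiction. ∎

### 2.2 Pencils

Consider a tight sequence. After an arbitrarily small rotation, its points have distinct $x$-coordinates. We pass to an ultraproduct and equip the ordered pairs of points of $P$ with the Loeb probability measure [13]. Coordinates now lie in an ordered extension of $\mathbb R$. We write $\operatorname{st}$ for the standard part, and $u\ll w$ if $u/w$ is infinitesimal. The indices $i,j,k,N$ below are always finite.

The *mark* $\xi(p)\in[0,1]$ of a point $p$ is the standard part of the fraction of $P$ to its left. For real $\alpha\in(0,1]$, let $x(\alpha)$ be the $\lceil\alpha n\rceil$-th smallest $x$-coordinate in $P$.

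The *pencil* of $a\in P$ is the list of the other points of $P$, sorted by the slope of their line to $a$, with ties broken by a fixed rule. Given a pair $(a,q)$, let $q_j$, $j\in\mathbb Z$, be the points around $q_0=q$ in this list. We call them *rows*, and put $b_j=b(a,q_j)$.

The shift $(a,q)\mapsto(a,q_1)$ and the flip $(a,q)\mapsto(q,a)$ preserve the measure. We will discard countably many null sets, together with their images under shifts and flips. The remaining pairs are *typical*. They have the following properties.

**(P1)** *The marks of $q_1,\dots,q_N$, and those of $q_{-1},\dots,q_{-N}$, have a common limit distribution $\nu=\nu_{a,q}$. The marks of the blockers with slopes between rows $0$ and $N$, each given weight $1/N$, converge to $K\nu$.*

The limits exist by the ergodic theorem, and $\nu$ is the conditional law of $\xi(q)$ given the shift-invariant $\sigma$-algebra. To identify the second limit, cut the plane by the lines from $a$ to every $N$-th row and by two vertical lines. There are $O(n/N)$ cells. By Observation 1, averaged over $a$ and the starting row, the expected discrepancy of a cell is $o(N)$.

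**(P2)** *The marks of $a,b_0,q$ are distinct, and $\xi(b_0)$ lies in the supports of $\nu_{a,q}$ and $\nu_{q,a}$.*

Pairs with equal marks form a null set, and two points lie in at most $\ell$ triples. This gives the first claim. By (P1), the conditional law of $\xi(b_0)$ is at most $\ell K\nu$, which gives the second.

From now on assume $\xi(a)<\xi(q)$. Let $\alpha_0$ be the infimum of the $\alpha$ with $\nu((\xi(a),\alpha))>0$.

**(P3)** *We have $\alpha_0<\xi(b_0)$, and $\nu((\alpha_0,\alpha))>0$ for all $\alpha>\alpha_0$.*

This is clear if $\alpha_0=\xi(a)$. Otherwise, the bound on the conditional law gives $\alpha_0\le\xi(b_0)<\xi(q)$ almost surely. So $\nu$ has no atom at $\alpha_0$, and both claims follow.

We send $a$ to infinity by using the projective coordinates
$$X=-\frac1{x-x_a},\qquad Y=\frac{y-y_a}{x-x_a}.$$
They preserve betweenness to the right of $a$. Let $X(\alpha)$ be the value corresponding to $x(\alpha)$, and let $Y_j$ be the $Y$-coordinate of $q_j$. For real $k>0$ put
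$$D^\pm(k)=|Y_{\pm\lfloor k\rfloor}-Y_0|.$$

For $\alpha\in(\alpha_0,\xi(b_0))$ not an atom of $\nu$, the *window* $V_N(\alpha)$ is the restriction of the configuration to $[X(\alpha),X(1)]\times[Y_0,Y_N]$, rescaled to the unit square. It is finite. By transfer, we may replace it by a real configuration that has the same triples and preserves any finitely many given polynomial inequalities. By (P1), the windows form a tight sequence as $N\to\infty$.

**Lemma 3.** *Let $\kappa,\rho>1$ be rational and let $(a,q)$ be typical.*

*(a) If $D^\pm(\kappa k)\ge\rho D^\pm(k)$ for both signs and all large $k$, then $\rho\le\kappa$.*

*(b) If $D^\pm(\kappa k)\le\rho D^\pm(k)$ for both signs and all large $k$, then $\kappa\le\rho$. Moreover, for windows starting at any row, the limit distributions of $Y$ have no atoms.*

*Proof.* Let $E$ be the set of pairs satisfying the hypothesis for all $k\ge k_0$, with $k_0$ chosen so that $(a,q)\in E$. The rows in $E$ have positive density, so they occur within $o(N)$ of every index in $[0,N]$. Fix $i$ and let $N$ be large.

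For (a), take row $N$ in $E$, and cut $[0,N]$ at rows of $E$ into $M=\lceil3\kappa^i\rceil$ nearly equal pieces. Each piece can be stretched by the factor $\kappa^i$ from one of its endpoints without leaving $[0,N]$. Its $Y$-length is therefore at most $\rho^{-i}(Y_N-Y_0)$. Summing gives $\rho^i\le M$ for all $i$.

For (b), an index interval of length $3N/\kappa^i$ in $[0,N]$ has a row of $E$ in its middle third. Applying the hypothesis $i$ times at this row, in both directions, shows that the interval has $Y$-length at least $\rho^{-i}(Y_N-Y_0)$. This excludes atoms, and gives $\lfloor\kappa^i/3\rfloor\le\rho^i$. We did not use that row $0$ is in $E$. ∎

We now compare the pencils of $a$ and $q$. Put $\nu'=\nu_{q,a}$. A closed interval $I\subset(\xi(a),1]$ is *admissible* if it avoids $\xi(q)$, has $\nu(I)>0$, and its endpoints are not atoms of $\nu$ or $\nu'$. Let $h(I)=\nu'(I)/\nu(I)$. Let $r_-(I)$ and $r_+(I)$ be the minimum and maximum of $|X(\alpha)-X(q)|$ over $\alpha\in I$. By (P2), $h(I)>0$ whenever $\xi(b_0)$ is interior to $I$.

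**Lemma 4.** *Let $I,J$ be admissible with $h(I)>0$. Put $\rho_-=\operatorname{st}(r_-(J)/r_+(I))$ and $\rho_+=\operatorname{st}(r_+(J)/r_-(I))$, allowing the value $\infty$.*

*(a) For $\kappa>h(J)/h(I)$ and all large $k$,*
$$D(\kappa k)\ge\frac{r_-(J)}{r_+(I)}\,D(k).$$
*The two $D$'s carry equal signs if $I$ and $J$ are on the same side of $\xi(q)$, and opposite signs otherwise. Both choices of signs are allowed.*

*(b) If $\rho_->1$, then $\rho_-\le h(J)/h(I)$. In particular, $r_-(J)\lesssim r_+(I)$ always holds.*

*(c) If $I,J$ are on the same side and $1<\kappa<\rho_-\le\rho_+<\kappa'$, then for all large $k$,*
$$D^\pm(\kappa k)\le\kappa'D^\pm(k),\qquad D^\pm(\kappa'k)\ge\kappa D^\pm(k).$$

*Proof.* Rotate the line $aq$ about $q$ until it has swept $k$ points of $P$. In the coordinates $(X,Y)$ it starts horizontally. Let $\sigma_k$ be the absolute value of its final slope. Among the swept points, $(\nu'(I)+o(1))k$ have marks in $I$.

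Suppose that $I$ is on the side where the line moves up. A point above the initial line with mark interior to $I$ has been swept if $Y-Y_0<\sigma_kr_-(I)$. It has not been swept if $Y-Y_0>\sigma_kr_+(I)$. The first $tk$ rows contain $(t\nu(I)+o(1))k$ marks in $I$. Hence, for $0<t<h(I)$ and for $t'>h(I)$, respectively,
$$D^+(tk)\le\sigma_kr_+(I),\qquad D^+(t'k)\ge\sigma_kr_-(I)\tag{2}$$
when $k$ is large. On the other side the same holds for $D^-$. The second inequality also applies to $J$, even if $h(J)=0$. Eliminating $\sigma_k$, for both senses of rotation, proves (a).

Applying (a) twice gives an inequality with equal signs, so (b) follows from Lemma 3(a).

For (c), exchange $I$ and $J$ in (a). This gives $D^\pm(tk)\le\kappa'D^\pm(k)$ for every $t<h(J)/h(I)$, and $t=\kappa$ is allowed by (b). Since $\kappa'>\rho_+$ is arbitrary, Lemma 3(b) gives $h(J)/h(I)\le\rho_+$. The last inequality now follows from (a). ∎

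Every admissible $J$ to the left of $\xi(b_0)$ has $h(J)>0$. Otherwise (a), with a short interval $I$ around $\xi(b_0)$, would give $D^+(k/2)\ge D^+(k)$ for large $k$. But at most $\ell$ rows have the same slope.

**Lemma 5.** *In the ultraproduct of a tight sequence, all differences $x(\beta)-x(\alpha)$ with real $0<\alpha<\beta<1$ have the same order of magnitude.*

*Proof.* Otherwise, up to reflection, there are $0<\alpha_1<\alpha_2<\alpha_3<1$ with $x(\alpha_2)-x(\alpha_1)\ll x(\alpha_3)-x(\alpha_2)$. Normalize these three coordinates to $0,\epsilon,1/\epsilon$, with $\epsilon$ infinitesimal. Restrict to $x\ge0$ and apply the map $(x,y)\mapsto(x,y)/(1+x)$. Tightness is preserved, and positive fractions of $P$ are now infinitely close to $x=0$ and to $x=1$.

After another reflection if necessary, there is a typical pair $(a,q)$ with $a$ in the first cluster, $q$ in the second, and $b_0$ in the halfplane $x\le1/2$. The $X$-width of the second cluster is then $\ll X(q)-X(b_0)$.

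For every row $j$ to the right of $a$, Lemma 4(b) gives
$$X(q_j)-X(\alpha)\asymp X(q_j)-X(\alpha')\qquad(\alpha_0<\alpha<\alpha'<\xi(b_j)).\tag{3}$$
Here we use a short interval $I$ around $\xi(b_j)$ and an interval $J\subset(\alpha_0,\alpha]$.

Choose $\alpha_0<\alpha<\alpha'<\xi(b_0)$ with $\nu((\alpha,\alpha'))>0$. In the windows $V_N(\alpha)$, the second cluster produces an atom of the $X$-marginal at $1$. By (3), the points with marks in $(\alpha,\alpha')$ stay away from $1$. This contradicts Lemma 2, once we show that the $Y$-marginal has no atoms.

Using (P3), choose in turn:

- a row $i$ with mark in $(\alpha_0,\xi(b_0))$;
- an interval $I\subset(\alpha_0,\xi(b_i))$ admissible for row $i$;
- a row $j$ with mark in $(\alpha_0,\min I)$;
- an interval $J\subset(\alpha_0,\xi(b_j))$ admissible for row $i$.

Apply Lemma 4(b) at row $j$ to short intervals around $\xi(b_j)$ and $\xi(q_0)$. It gives
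$$X(q_i)-X(q_j)\lesssim X(q_j)-X(\max J).$$
Hence, at row $i$, the intervals $I,J$ have $\rho_->1$. By (3), they have $\rho_+<\infty$. Lemmas 4(c) and 3(b) now show that the $Y$-marginal has no atoms. ∎

**Corollary 6.** *There is a $c\in(0,1)$ with the following property. Suppose that the distribution of $x$ on $P$ in a tight sequence converges to a probability measure that is not a point mass. Then this measure has no atoms, and it gives mass $O(r^c)$ to the $r$-neighborhood of almost every point.*

*Proof.* By Lemma 5, the second and third quartile intervals of a tight sequence have lengths within a bounded factor $\Lambda$. One $\Lambda$ eventually works for all tight sequences, as otherwise a diagonal sequence would violate the lemma.

Apply this to vertical strips. The function $u(\alpha)=\operatorname{st}x(\alpha)$ is strictly increasing, and its increments on $[\alpha-t,\alpha]$ and $[\alpha,\alpha+t]$ are within a factor $\Lambda$ whenever $[\alpha-2t,\alpha+2t]\subset(0,1)$. Halving a short interval thus divides the increment by at most $1+\Lambda$. So $u(\alpha+t)-u(\alpha)\gtrsim t^{\log_2(1+\Lambda)}$, locally uniformly in $(0,1)$. ∎

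### 2.3 A spread sequence

**Proposition 7.** *There is a spread sequence of planar configurations, each of which is its own model.*

*Proof.* We show that the windows of a typical pair are spread. By Lemma 5, we can normalize $x$ so that $\operatorname{st}x(\alpha)$ is finite and strictly increasing on $(0,1)$. Typical marks are continuity points of this function. Hence two rows have equal marks exactly when they are infinitely close in $x$. We call such rows *twins*.

By Corollary 6 applied to the windows, $\nu$ has no atoms to the right of $\xi(a)$. Also, the marks within $x$-distance $r$ of $q$ have $\nu$-mass $O(r^c)$. Put $\gamma=c/4$. Constants in this proof may depend on the pair.

*Growth of $D$.* Take short admissible intervals around two continuity points in $\operatorname{supp}\nu\cap(\alpha_0,\xi(b_0))$. Then $\rho_-$ and $\rho_+$ are as close as we wish to the same number greater than $1$. So Lemma 4(c) applies with $\kappa'\le\kappa^{1+\gamma}$. By iteration,
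$$L^{1/(1+\gamma)}\lesssim \frac{D^\pm(Lk)}{D^\pm(k)}\lesssim L^{1+\gamma}\qquad(L\ge1,\ k\ge k_0).\tag{4}$$
The measure $\nu$ has mass on both sides of $\xi(q)$, so Lemma 4(a) and (4) give $D^+\asymp D^-$. We write $D$ for either. From (2) we get $\sigma_k\gtrsim D(k)$. In particular, a row to the right of $a$ that is not a twin of $q$ lies finitely many places from $a$ in the pencil of $q$. It therefore forms a typical pair with $q$.

*Rows that are not twins.* Lemma 4(b), with $J$ fixed, gives $h(I)\lesssim r$ for admissible $I$ within a small $x$-distance $r$ of $q$. Also, $\nu'$ has no atom at $\xi(q)$, by (P2). Hence the marks within distance $r$ of $q$ have $\nu'$-mass $O(r^{1+c})$.

Apply the maximal ergodic inequality to the pencil of $q$, on each invariant set where this last constant is bounded. Then apply the Borel–Cantelli lemma over dyadic $r$. Almost surely, for all $k'$ and $r$, only $O(k'r^{1+c-\gamma})$ of the points within $k'$ places of $a$ in that pencil are within $x$-distance $r$ of $q$.

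Consider a row $q_i$ with $|i|\le k$ whose $x$-distance from $q$ is between $r/2$ and $r$, where $k\ge k_0$ and $r$ is small. Its slope from $q$ is $O(D(k)/r)$. By (4), it lies within $O(kr^{-1-\gamma})$ places of $a$ in the pencil of $q$. Summing over dyadic distances, we find $O(kr^{c-2\gamma})$ non-twins $q_i$ with $|i|\le k$ within $x$-distance $r$ of $q$.

*Twins.* Partition the points of $P$ in a window $V_N(\alpha)$ into classes of twins. Each class has $o(N)$ points. For a class $Q$ other than the last, let $z$ be the next point of $P$ in the window to its right. The pairs $(p,z)$ with $p\in Q$ are typical. By (P2), their blockers lie in the open vertical strip between $Q$ and $z$. In the window, this strip contains at least $|Q|/\ell$ blockers and no point of $P$.

By Observation 1, the classes of size at least $u$ therefore contain a fraction of the window that tends to zero as first $N\to\infty$ and then $u\to\infty$. By the ergodic theorem, a typical row has only finitely many twins.

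*The bound for $P$.* Fix a row $j$ of the window. By (4) at this row, $|Y_i-Y_j|\le r(Y_N-Y_0)$ implies $|i-j|\lesssim Nr^{1/(1+\gamma)}+1$. So the ball of radius $r$ about $q_j$ in the rescaled window contains at most $C_j(Nr^s+1)$ points of $P$, where $s=1+\gamma$. The constant $C_j$ depends only on the pair $(a,q_j)$. By the ergodic theorem, it is bounded outside a set of rows of arbitrarily small density. This proves (1) for $P$. For each $N$, only finitely many dyadic radii have to be preserved in the transfer to a real configuration.

*The bound for $B$.* Now let $n$ be the number of points of $P$ in the window. After discarding $\varepsilon n$ of them, each dyadic square of side $r$ contains at most $C(nr^s+1)$, where $C\ge1$. Call the square *heavy* if it contains more than $2KC(nr^s+u)$ blockers.

The maximal heavy squares are disjoint, and there are $O(n/u)$ of them. They extend to a convex partition with $O(n/u)$ cells. If they contain $M$ blockers in total, Observation 1 gives
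$$M/2-K\varepsilon n\le\varepsilon n+O_\varepsilon(n/u)+o(n).$$
For large $u$ we get $M=O(\varepsilon n)$. The other blockers satisfy (1). ∎

## 3 Thin slabs and rigidity

### 3.1 Slabs

Write the points of $\mathbb R^d$ as $(x,y)$ with $x\in\mathbb R^{d-1}$, and put $\hat x=(1,x)$. A parameter $\theta=(\theta_0,t)\in\mathbb R\times\mathbb R^{d-1}$ describes the hyperplane $y=\theta\cdot\hat x$.

For $m>0$ and $\delta=m/n$, the *slab* $W_m(\theta)$ is the restriction of a model to $|y-\theta\cdot\hat x|\le\delta$. We give it the coordinates $(x,(y-\theta\cdot\hat x)/\delta)$. Let $\mathrm{Leb}$ be the uniform probability measure on $[-1,1]$.

**Lemma 8.** *Consider a spread sequence, possibly with labels $v:S\to\mathbb R^k$. Suppose that the labelled empirical measures converge, without loss of mass, to $\tilde\mu_P$ and $\tilde\mu_B$. Let $m\to\infty$ and $m/n\to0$.*

*(a) For almost every $t$, each of $\tilde\mu_P,\tilde\mu_B$ has the form $\frac12\int\nu^\theta\,d\theta_0$, with $\nu^\theta$ carried by the hyperplane $\theta$. We regard $\nu_P^\theta,\nu_B^\theta$ as measures in $(x,v)$.*

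*(b) With mass $1/m$ at each point, $W_m(\theta)$ converges to $\nu_P^\theta\times\mathrm{Leb}$ and $\nu_B^\theta\times\mathrm{Leb}$, locally in measure as a function of $\theta$. The total masses converge locally in $L^1$.*

*(c) Let $\Theta'$ be a bounded measurable set on which $\nu_P^\theta\ne0$, and let $\Theta_n\subset\Theta'$ have measure bounded below. Along a subsequence, there are $\theta_n\in\Theta_n$ tending to some $\theta\in\Theta'$ such that the slabs $W_m(\theta_n)$ are spread and have the limits in (b).*

*Proof.* Fix $\varepsilon$, and let $S'$ be the set retained in (1). For a function $f$ on $S'$ with $|f|\le1$ and a bounded function $\psi$ of compact support, put
$$A^\psi_\delta(\theta)=\frac1{n\delta}\sum_{p\in S'}f(p)\,\psi\Bigl(\frac{y_p-\theta\cdot\hat x_p}\delta\Bigr).$$
Norms are taken with respect to $\omega(t)\,d\theta$, where $\omega\ge0$ is smooth with compact support.

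Suppose first that $\int\psi=0$. The autocorrelation $\chi$ of $\psi$ also has integral zero. Expand $\|A_\delta^\psi\|_2^2$ and integrate over $\theta_0$. A pair $p,q$ with difference $(\Delta x,\Delta y)$ contributes $n^{-2}f(p)f(q)$ times
$$\frac1\delta\int\chi\Bigl(\frac{\Delta y-t\cdot\Delta x}\delta\Bigr)\omega(t)\,dt .$$
This is $O(1/\delta)$. It is also $O(\delta/|\Delta x|^2)$, since the density of $t\cdot\Delta x$ has Lipschitz constant $O(|\Delta x|^{-2})$. It vanishes unless $|\Delta y|\lesssim\delta+|\Delta x|$. So it is $O(\delta/(\delta+|p-q|)^2)$, and (1) gives
$$\|A_\delta^\psi\|_2^2\lesssim\delta^{s-1}+(n\delta)^{-1}.$$

Now let $\int\psi=\int\psi'=1$, with $\psi'$ continuous, and fix $\delta'>0$. Apply the estimate to the differences between consecutive dyadic scales. Summing gives
$$\|A_\delta^\psi-A_{\delta'}^{\psi'}\|_2\lesssim_\varepsilon\delta'^{(s-1)/2}+m^{-1/2}.$$
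Including the discarded points changes each function by $O(\varepsilon)$ in $L^1$.

Let $f$ be a bounded continuous function of $(x,v)$, restricted to $P$ or to $B$. As $n\to\infty$, the full sum $A_{\delta'}^{\psi'}$ tends to a smoothing of the distribution of $y-t\cdot x$ under $f\tilde\mu$. Our estimates show that these smoothings converge in $L^1$ as $\delta'\to0$, and that the full sum $A_\delta^\psi$ has the same limit. Taking normalized indicators of intervals for $\psi$ proves (a) and (b).

For (c), integrate over a bounded set of parameters. On average, a slab contains $O(\varepsilon m)$ discarded points. Two points $p,q\in S'$ can lie in a slab at rescaled distance at most $r\le1$ only if $|p-q|\lesssim r$. They do so for a set of parameters of measure $O(r\delta^2/(r\delta+|p-q|))$. By (1), the average number of such pairs is $O_\varepsilon(m(mr^s+1))$.

Fix $s'\in(1,s)$. Apply Markov's inequality and sum over dyadic $r\ge m^{-1/s}$. On average, only $O_\varepsilon(m/C')$ points of $S'$ have more than $C'(mr^{s'}+1)$ neighbors in $S'$ within rescaled distance $r$, for some $r$. Use this for a rapidly decreasing sequence of values of $\varepsilon$. Outside a set of parameters of arbitrarily small measure, the slabs then satisfy (1) with exponent $s'$ and uniform constants.

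A pair at distance at least $r$ lies in the slab for a set of parameters of measure $O(\delta^2/r)$. If $r\to0$ slowly, such pairs without a triple therefore number $o(m^2)$ on average. By (1) for the slab, only $o(m^2)$ of its pairs have $|\Delta x|<r$.

Finally, by Lusin's theorem, restrict to a compact set containing almost all of the measure of $\Theta'$, on which $\nu_P^\theta$ and $\nu_B^\theta$ are continuous. Choose $\theta_n\in\Theta_n$ in it, avoiding all the exceptional sets, and pass to a convergent subsequence. ∎

A spread sequence is *regular* if
$$\mu_P=\nu_P\times\mathrm{Leb},\qquad\mu_B=\nu_B\times\mathrm{Leb},$$
and the support of $\nu_P$ affinely spans $\mathbb R^{d-1}$. Its *ratio* is $\lim|B|/n$. Since $\mu_P$ vanishes on lines, $\nu_P$ has no atoms.

Put $\Theta=\{\theta:\|\theta\|_1<1\}$. For almost every $\theta\in\Theta$, the slices of a regular sequence are $\nu_P$ and $\nu_B$ themselves.

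Proposition 7 and Lemma 8 give a regular sequence in the plane whose members are their own models. We call it the *initial sequence*, and fix a number $K_0$ larger than its ratio.

### 3.2 Maximal dimension

We use the following theorem from [2]. Suppose that a real matrix has $N$ columns, at most $q$ nonzero entries in each row, and at least $k$ in each column. If the supports of any two columns share at most $t$ rows, then its kernel has dimension at most $(qtN/2k)^2$.

**Lemma 9.** *The dimension of a regular sequence of ratio less than $K_0$ is bounded in terms of $K_0$ and $\ell$.*

*Proof.* Repeatedly delete points lying in fewer than $n/(100(K_0+1))$ triples. At most $n^2/100$ triples are lost, so at least $n/2$ points of $P$ remain. The remaining relations $b=(1-\lambda)p+\lambda q$ form a matrix as above, with $q=3$ and $t=\ell$. All affine functions lie in its kernel. Hence the remaining points span a flat $L$ of bounded dimension.

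If $L\ne\mathbb R^d$, then a positive fraction of $P$ lies outside $L$. Some such point $p$ has at least $n/3$ triples whose other end is in $L$. They use at least $n/(3\ell)$ blockers in $\operatorname{aff}(L,p)\setminus L$. Replace $L$ by $\operatorname{aff}(L,p)$. This can happen at most $3\ell K_0$ times. ∎

From now on, $d\ge2$ is the largest such dimension. A regular sequence of dimension $d$ and ratio less than $K_0$ is called *maximal*.

### 3.3 Rigidity

A *flex* of a model is a map $v:S\to\mathbb R^d$ such that, for each triple with $b=(1-\lambda)p+\lambda q$,
$$v(b)-(1-\lambda)v(p)-\lambda v(q)\ \text{ is parallel to }\ q-p.\tag{5}$$
A flex is *trivial* if it comes from a projective vector field $z\mapsto c+Az+(L\cdot z)z$. The model is *rigid* if all its flexes are trivial.

**Observation 10.** *Up to projective equivalence, there are finitely many rigid models with a given number of points. Each has a representative with algebraic coordinates.*

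*Proof.* Fix the system of triples. The flexes form the tangent space to the equations $(b-p)\wedge(q-p)=0$. At a rigid model, this is the tangent space of the projective orbit. By the implicit function theorem, all nearby solutions lie in the orbit. The rigid models form a semialgebraic set over $\mathbb Q$. Such a set has finitely many connected components, and each contains an algebraic point. ∎

**Proposition 11.** *Every maximal sequence has a subsequence whose members contain rigid subconfigurations with all but $o(n^2)$ of the triples.*

*Proof.* We first prune the configurations, and then show that any remaining flex is trivial.

*Pruning.* The degree of a point is the number of its triples. Pass to a subsequence in which the distribution of $\deg(b)/n$ over $B$ converges, and let $\eta_n\to0$ slowly. Repeatedly delete blockers of degree less than $\eta_nn$ and points of $P$ of degree less than $n/2$.

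The deleted blockers account for $o(n^2)$ triples. While fewer than $n/4$ points of $P$ have been deleted, each newly deleted one misses at least $n/4-1$ triples for other reasons. Hence only $o(n)$ points of $P$ and $o(n^2)$ triples are lost. If $\eta_n$ decreases slowly enough, then:

- no remaining point has all its triples on one line of the model;
- for every $\varepsilon>0$ there is a $c>0$ such that all but $\varepsilon n$ remaining blockers have degree at least $cn$.

The pruned sequence is spread, with the same $\mu_P$ and with $\mu_B\le\nu_B\times\mathrm{Leb}$. Suppose that infinitely many of its members have a nontrivial flex $v$.

*Normalizing the flex.* Let $r$ be the infimum of $\max_{S\setminus E}|v-u|$, over all trivial flexes $u$ and all sets $E$ of at most $n/(8\ell)$ points. For any such $E$, each $p\in P$ has at least $3n/8$ triples whose other two points avoid $E$.

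If $r=0$, then some $v-u$ vanishes outside some $E$. By (5), applied on two different lines, it vanishes on $P$ and then on $B$. So $r>0$. Rescaling and subtracting a trivial flex, we may assume that $r=1$ and that $|v|\le2$ outside a set $E$ as above.

No mass of $v$ escapes to infinity. Indeed, fix $\varepsilon$ and take $c$ small. Since the sequence is spread, all but $\varepsilon n$ points $p\in P$ have at least $n/4$ triples with $b,q\notin E$ and $|b-q|\ge c$. Two of their lines make an angle of at least $c$, so (5) bounds $v(p)$. The same argument bounds $v$ on all blockers of degree at least $c'n$, if $\varepsilon$ is small compared to $c'$. We may therefore use $v=(v_x,v_y)$ as the labels in Lemma 8.

*The normal velocity is affine on hyperplanes.* We claim that for almost every $\theta\in\Theta$, the function
$$g=v_y-t\cdot v_x$$
agrees $\nu_P^\theta$-almost everywhere with an affine function of $x$. Otherwise, apply Lemma 8(c) to the set of exceptions, with $m\to\infty$ very slowly.

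Consider a triple in one of the selected slabs. In the original coordinates, the vector in (5) is $\tau(q-p)$, where $|\tau|\le2\max|v|/|p-q|$ and the maximum is over the triple. The functional $(x,y)\mapsto y-t\cdot x$ has absolute value at most $2\delta$ on $q-p$. For all but $o(m^2)$ triples we have $|p-q|\ge\delta^{1/3}$ and $\max|v|\le\delta^{-1/3}$. For these,
$$|g(b)-(1-\lambda)g(p)-\lambda g(q)|\le4\delta^{1/3}.$$
Delete the other triples.

Choose a large generic constant $M$. Delete the points of $P$ with $|g|>M$ and the blockers with $|g|>2M$. The latter deletion removes no further triple. Add $g/(3M)$ to the coordinates $x$ of the slab. For large $M$, the limit measures are products with $\mathrm{Leb}$, the limit of $P$ spans $\mathbb R^{d+1}$, and the ratio is less than $K_0$. Each blocker is within $4\delta^{1/3}$ of its segments.

These errors can be removed. There are finitely many triple systems on at most $N$ points. By compactness, there is an $\epsilon(N)>0$ such that every placement of such a system in the cube with errors at most $\epsilon(N)$ is within $1/N$ of an exact one. Here exact means that each blocker lies on its closed segments. Choose $m$ to grow so slowly that $4\delta^{1/3}\le\epsilon(m^2)$.

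Moving points by $m^{-2}$ preserves (1) and the limit measures. By (1), only $o(m^2)$ triples have coinciding points, and we delete them. We obtain a regular sequence of dimension $d+1$ and ratio less than $K_0$. This contradiction proves the claim.

Write the affine function as $\Gamma(\theta)\cdot\hat x$. It is unique because $\nu_P$ spans, and $\Gamma:\Theta\to\mathbb R^d$ is measurable. By Fubini's theorem, $\tilde\mu_P$-almost every $(x,y,v)$ satisfies
$$\Gamma(y-t\cdot x,\,t)\cdot\hat x=v_y-t\cdot v_x\tag{6}$$
for almost all $t$ with $(y-t\cdot x,t)\in\Theta$.

*The map $\Gamma$ is a polynomial.* For $\nu_P$-almost every $x$, the function $w_x=\Gamma\cdot\hat x$ is affine, up to null sets, on the hyperplanes orthogonal to $\hat x$. Fix such an $x$, and choose affinely independent points $x_1,\dots,x_d\ne x$ with the same property. Then $w_x$ is a linear combination of the $w_{x_i}$.

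Let $\Delta_u$ be the difference operator with step $u$. For each $i$, split $u$ into a vector orthogonal to $\hat x_i$ and a vector orthogonal to $\hat x$. Expand $\Delta_u^{3d}$, using the $i$-th splitting in the $i$-th group of three factors. Each term contains either two differences orthogonal to $\hat x$, or two differences orthogonal to $\hat x_i$ for every $i$. Hence $\Delta_u^{3d}w_x=0$ almost everywhere, locally and for small $u$.

Thus $w_x(\theta)$ is a fixed combination of the values $w_x(\theta+ju)$, $1\le j\le3d$. We can choose $u$ so that these points avoid a given set of small measure, so $w_x$ is locally essentially bounded. Its distributional derivatives of order $3d$ then vanish. It follows that $\Gamma$ agrees almost everywhere with a polynomial, for which (6) holds for all $t$.

Now take a limit law of a random labelled triple. Its ends are independent with law $\tilde\mu_P$, and the law of $(b,p)$ is at most $\ell\tilde\mu_B\times\tilde\mu_P$. Almost surely the three points are distinct and satisfy (5). So (6) also holds for $b$ whenever the hyperplane contains the line $pq$. Almost every $b$ lies on infinitely many such nonvertical lines. The polynomial identity (6) therefore holds for $b$ and all $t$.

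*The map $\Gamma$ is projective.* Fix $\theta$, and let $Q_x(\zeta)=D^2\Gamma(\theta)[\zeta,\zeta]\cdot\hat x$. For fixed $x$, the polynomial $\Gamma\cdot\hat x$ is affine either on finitely many hyperplanes orthogonal to $\hat x$ or on all of them. Since $\mu_P$ and $\mu_B$ are bounded by products with $\mathrm{Leb}$, the second case holds at all three points of almost every triple. At these points,
$$Q_x(\zeta)=(\hat x\cdot\zeta)(L_x\cdot\zeta)\quad\text{for some vector }L_x.$$

If $d=2$, then $Q_x(-x,1)$ is a polynomial in $x$ with infinitely many zeros, so it vanishes identically. Hence $D^2\Gamma[\zeta,\zeta]$ is parallel to $\zeta$ for all $\zeta$.

If $d\ge3$, the identity $Q_b=(1-\lambda)Q_p+\lambda Q_q$ gives
$$(\hat x_b\cdot\zeta)\,((L_b-L_q)\cdot\zeta)=(1-\lambda)(\hat x_p\cdot\zeta)\,((L_p-L_q)\cdot\zeta).$$
So $L_p-L_q$ is a multiple of $\hat x_b$. Three points on the three open sides of a nondegenerate triangle are never collinear. The three differences of $L$ around a triangle sum to zero, so they vanish for almost every nondegenerate triangle. As $\nu_P$ is not carried by a line, $L_x$ is almost surely constant. Since $\nu_P$ spans, $D^2\Gamma[\zeta,\zeta]$ is again parallel to $\zeta$.

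In both cases, $\partial_i\partial_j\Gamma_k=\delta_{ik}L_j+\delta_{jk}L_i$ for a vector $L(\theta)$. Symmetry of the third derivatives gives $\partial_iL_i=0$ and $2\partial_iL_j=\partial_jL_i$ for all $i\ne j$. So $L$ is constant, and $\Gamma(\theta)=c+A\theta+(L\cdot\theta)\theta$.

Substitute this in (6) and compare coefficients of $t$. We find that $v$ is the value at $(x,y)$ of one fixed projective vector field $u$. Its quadratic part is $\bigl((Ae_0)\cdot(0,x)+L_0y\bigr)(x,y)$, where $e_0=(1,0,\dots,0)$.

This holds at all points of almost every triple. By the second property of the pruning, it also holds $\tilde\mu_B$-almost everywhere. Hence $|v-u|\le1/2$ on all but $o(n)$ points, contradicting $r=1$. ∎

Consider a maximal sequence. A slab $W_m(\theta)$, or its parameter, is *$\varepsilon$-good* if:

- with mass $1/m$ at each point, its two measures are within $\varepsilon$ of $\mu_P$ and $\mu_B$ in the Lévy–Prokhorov metric;
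- it has a rigid subconfiguration containing triples for all but $\varepsilon m^2$ of its pairs.

We fix one such subconfiguration, depending only on the set of points in the slab, and call it the *core*. Let $N(\theta)$ be the number of points of $P$ in the slab.

**Corollary 12.** *For every $\varepsilon>0$, every sufficiently large fixed $m$, and all large $n$, the parameters in $\Theta$ that are not $\varepsilon$-good have measure at most $\varepsilon$. Moreover, $\int_\Theta|N(\theta)/m-1|\,d\theta\le\varepsilon$.*

*Proof.* Otherwise, choose counterexamples with $m\to\infty$ and $m/n\to0$. The integral tends to zero by Lemma 8(b). By Lemma 8(c), we can select slabs that are not good and form a maximal sequence with the same limits. This contradicts Proposition 11. ∎

## 4 From rigidity to a linear equation

A *lift* of a point $p$ of a model is a nonzero multiple $\tilde p$ of $(1,p)\in\mathbb R^{d+1}$.

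**Proposition 13.** *There is a maximal sequence whose large members admit lifts and nonzero reals $\alpha,\beta$ such that $\Omega(n^2)$ ordered triples $(p,b,q)$ satisfy*
$$\tilde b=\alpha\tilde p+\beta\tilde q.\tag{7}$$

It suffices to obtain $\Omega(n^2)$ triples whose coefficients in (7) take boundedly many values. The argument depends on $d$.

### 4.1 Dimension at least three

Here we show that a positive fraction of all triangles lie in cores of bounded size.

*Proof of Proposition 13 for $d\ge3$.* Only countably many lines have positive $\nu_P$-mass. Almost every point lies on at most one of them, and none has full mass. So the pairs that span a $\nu_P$-null line have positive measure.

Hence there is a $c_1>0$ with the following property. For every $\eta>0$, and sufficiently small $\rho,\varepsilon>0$, each $\varepsilon$-good core has at least $c_1m^2$ triples $(p,b,q)$ such that the triangle $x_px_qx_z$ has area at least $\rho$ for all but $\eta m$ points $z\in P$ of the slab.

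By the Cauchy–Schwarz inequality, there are at least $c_2m^3$ choices of such a triple and a point $z$ for which the core also has a triple $(z,b,q')$. Here $c_2$ depends only on $c_1,K_0,\ell$. Take $\eta$ and $\varepsilon$ small. For at least half of the choices, the area is at least $\rho$, and the pairs $zp$ and $zq$ have triples in the core.

Fix $m$ as in Corollary 12. Three points whose projections span area at least $\rho$ lie in $W_m(\theta)$ for a set of $\theta\in\Theta$ of measure $O((m/n)^3/\rho)$. Integrating over the good parameters gives $\Omega(n^3)$ distinct choices of $(p,q,z)$. Fix a point $z$ occurring in $\Omega(n^2)$ of them, and a lift $\tilde z$.

For each $p\in P$ that has a triple with $z$, choose $\tilde p$ so that $\tilde z+\tilde p$ is a lift of $b(z,p)$. For a blocker $b=b(z,q')$, put $\tilde b=\tilde z+\tilde q'$. If there are several such $q'$, choose one at random. This retains an expected fraction of at least $1/\ell$ of our choices.

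For a retained choice, the coefficients in (7) are projective invariants of the points $z,p,q,q',b,b(z,p),b(z,q)$. These points lie in one core. By Observation 10, the coefficients belong to a fixed finite set. ∎

### 4.2 Dimension two

If $d=2$, the initial sequence is maximal, and we work with it. Only few triangles now lie in a slab, so we have to compare distant cores.

Fix a small $\varepsilon$, and then $m\ge1/\varepsilon$ as in Corollary 12. Given $Z\subseteq P$, say that a good core is *inside* if at most $3\ell$ of its points of $P$ are not in $Z$. Say that it is *outside* if at most $3\ell$ of them are in $Z$. The set $Z$ is *closed* if every good core is inside or outside.

**Lemma 14.** *For small $\varepsilon$ and large $n$, there is a set of good parameters, called clean, whose measure is bounded below and which has the following property. For every closed $Z$, either all clean cores are inside or all are outside.*

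*Proof.* For good $\theta$, let $mf(\theta)$ be $3\ell$ plus the number of points of $P$ in the slab but not in its core. For other $\theta$, put $f=1+N(\theta)/m$. By Corollary 12, $\int_\Theta f=O(\varepsilon)$. Call a good $\theta$ with $|\theta|\le1/10$ *clean* if:

- the average of $f$ on every disc about $\theta$ of radius at most $1/2$ is at most $\sqrt\varepsilon$;
- $\theta$ is a density point of the set of good parameters with the same core.

By the Hardy–Littlewood maximal inequality, only a set of measure $O(\sqrt\varepsilon)$ in the disc $|\theta|\le1/10$ is not clean.

Since $\nu_P$ has no atoms, there is a $c_1>0$ such that, for all small $\varepsilon$, a good slab has at most $m/10$ points of $P$ with $x$ in any interval of length $2c_1$. Call a pair *separated* if $|x_p-x_q|\ge c_1$. The constants below do not depend on $\varepsilon$ or $m$.

Fix a closed $Z$ and a disc $\Delta$ of radius $R\le1/2$ about a clean parameter. Let $a(R)$ be the fraction of $\Delta$ occupied by outside parameters. Put $\delta=m/n$ and $w=\min(R,\delta)$.

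The parameters whose slab contains $p$ form a band of width $\asymp\delta$ and direction $(-x_p,1)$. Call $p$ *long* if its band meets $\Delta$ in area at least $c_0Rw$. For a small constant $c_0$, every band through a given $\theta\in\Delta$ is long unless it is nearly perpendicular to the radius through $\theta$. So all but $m/10$ points of $P$ in any good slab with parameter in $\Delta$ are long.

The integral over $\Delta$ of the number of points of $P\setminus Z$ in the slab is $O(mR^2(a+\sqrt\varepsilon))$. Hence $P\setminus Z$ has $O(m(R/w)(a+\sqrt\varepsilon))$ long points. Every outside slab contains $\Omega(m^2)$ separated pairs of such points. The two bands of a separated pair meet within $\Delta$ in area $O(w^2)$. Double counting gives
$$a\le C(a+\sqrt\varepsilon)^2.$$

So $a(R)$ avoids the interval $(\sqrt\varepsilon,1/(4C))$. If the core at the center is inside, then $a(R)\to0$ as $R\to0$. By continuity, $a(1/2)\le\sqrt\varepsilon$. The same argument applies to the complement of $Z$.

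If one clean core were inside and another outside, then inside, outside, and non-good parameters would each have measure $O(\sqrt\varepsilon)$ in the disc $|\theta|\le2/5$. This is impossible. ∎

*Proof of Proposition 13 for $d=2$.* By Observation 10, the good cores have finitely many representatives, with coordinates in a real number field $\mathbb F$. Write their points as vectors $w_p$ with first coordinate $1$.

Choose a finite set $\Sigma$ of places of $\mathbb F$, including the archimedean ones, such that the ring $\mathcal O$ of $\Sigma$-integers is principal and contains all these coordinates. Enlarge $\Sigma$ so that, in every representative, all nonzero $3\times3$ determinants and all coefficients in the relations $w_b=\alpha_0w_p+\beta_0w_q$ are units.

Choose homogeneous coordinates in which one clean core, the *base*, equals its representative. Every good core consists of the points $[Gw_p]$ for an invertible matrix $G$.

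*All clean cores are defined over $\mathbb F$.* Any $3\ell+1$ points of $P$ include four with no three collinear. If four such points of a core are $\mathbb F$-rational, then $G$ can be taken over $\mathbb F$. So the rational points of $P$ form a closed set. The base is inside, and Lemma 14 applies.

*Places outside $\Sigma$.* Give each rational point a primitive lift $\tilde p\in\mathcal O^3$. Fix a place $\pi\notin\Sigma$ and a nonzero linear form $L$ over its residue field. Let $Z$ be the set of rational points of $P$ with $L\tilde p\equiv0\pmod\pi$.

For a rational core, scale $G$ to be integral at $\pi$ and nonzero modulo $\pi$. Suppose that a core has more than $3\ell$ points in $Z$. Then it is rational, and $LG$ vanishes on three vectors $w_p$ with unit determinant. So $LG\equiv0$.

Conversely, if $LG\equiv0$, then every point of $P$ in the core with $Gw_p\not\equiv0$ lies in $Z$. The other points are collinear, so there are at most $\ell$ of them. Thus $Z$ is closed, and a rational core is inside exactly when $LG\equiv0$.

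The base is outside for every $L$. By Lemma 14, so is every clean core, and its matrix $G$ is invertible modulo $\pi$. Its vectors $Gw_p$ therefore differ from the lifts $\tilde p$ by units at $\pi$. This holds for all $\pi\notin\Sigma$. Hence, for every triple of a clean core, the coefficients in (7) are units of $\mathcal O$.

*Places in $\Sigma$.* Extend each absolute value $|\cdot|_\pi$, $\pi\in\Sigma$, to the abstract field $\mathbb R$, and use the maximum norm on vectors and matrices. Call a triple *tame* if, for each $\pi\in\Sigma$, the three terms of its linear relation have norms within a factor $C_1$. This does not depend on the lifts. The constant $C_1$ is chosen next.

Take $\varepsilon_1$ very small, depending on $\Sigma$, and $m_1\ge2m$ as in Corollary 12. The cores of the $\varepsilon_1$-good slabs $W_{m_1}$ again have finitely many representatives. For three independent vectors of a representative and any matrix $G$, we have $\max\|Gw_p\|_\pi\ge c\|G\|_\pi$, with a fixed $c>0$. So $\|Gw_p\|_\pi\asymp\|G\|_\pi$ for all points of the core outside one line.

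As $\varepsilon_1\to0$, the fraction of a good slab on any line tends to zero. Given $\eta>0$, we can thus choose $\varepsilon_1$, $m_1$, and $C_1$ so that each $\varepsilon_1$-good slab has at most $\eta m_1^2$ triples that are not tame.

Put $\delta_1=m_1/n$. Consider the pairs $(\theta,\theta')$ such that $\theta$ is clean, $W_{m_1}(\theta')$ is $\varepsilon_1$-good, and $\|\theta-\theta'\|_1\le\delta_1/2$. They have measure $\Omega(\delta_1^2)$, and satisfy $W_m(\theta)\subseteq W_{m_1}(\theta')$. Integrate over them the number of triples with separated ends in the core of $W_m(\theta)$.

The total is $\Omega(\delta_1^2m^2)=\Omega(\delta^2m_1^2)$. A separated pair lies in $W_m(\theta)$ for a set of $\theta$ of measure $O(\delta^2)$. So the triples that are not tame contribute $O(\eta\delta^2m_1^2)$, and any single triple contributes $O(\delta^2\delta_1^2)$. For small $\eta$, there are therefore $\Omega(n^2)$ tame triples in clean cores.

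By Dirichlet's unit theorem for $\mathcal O$, we can multiply each lift by a unit so that $\|\tilde p\|_\pi\asymp H(p)$ for all $\pi\in\Sigma$. Here $H(p)$ is a positive number independent of $\pi$, and the constants depend only on $\mathbb F$ and $\Sigma$.

For our tame triples, $\alpha$ is a unit with $|\alpha|_\pi\asymp H(b)/H(p)$ for all $\pi\in\Sigma$. The product formula forces $|\alpha|_\pi\asymp1$. Only finitely many units satisfy this, and the same argument applies to $\beta$. ∎

## 5 Superlinearity of the blocking number

We use three classical results.

- **Balog–Szemerédi and Freiman** [1, 19]. Let $A,A'$ have size $O(n)$ in a torsion-free abelian group. Suppose that $\Omega(n^2)$ pairs in $A\times A'$ have $O(n)$ distinct sums. Then a proper generalized arithmetic progression of bounded rank and size $O(n)$ contains $\Omega(n)$ elements of $A$.
- **Furstenberg–Katznelson** [8]. For fixed $k$ and $c>0$, and large $L$, every subset of $[L]^2$ of density at least $c$ contains a homothetic copy of $[k]^2$.
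- **Chasles** (see [9]). If two plane cubics meet in exactly nine distinct points, then every cubic through eight of them contains the ninth.

**Theorem 15.** *For every $\ell\ge2$, we have $b_\ell(n)/n\to\infty$.*

*Proof.* Otherwise Proposition 13 applies. We first thin out the $\Omega(n^2)$ ordered triples satisfying (7).

Discard the exceptional points in (1), for a small $\varepsilon$. Each point of the model then has bounded multiplicity. Choosing one point at random from each class of coinciding points retains a positive fraction of the triples. Next, keep at most one ordered triple on each line of the underlying planar configuration. There remain $\Omega(n^2)$ triples, and their points have distinct lifts.

*Finding grids.* The triples define a bipartite graph between $A=\{\alpha\tilde p\}$ and $A'=\{\beta\tilde q\}$, with $\Omega(n^2)$ edges and $O(n)$ distinct sums along the edges. Delete the vertices of $A$ of degree less than a small multiple of $n$. The first result above gives a progression $Q$ incident to $\Omega(n^2)$ edges.

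Keep the vertices $a'\in A'$ with $\Omega(n)$ neighbors in $Q$. Each gives a set of $\Omega(n)$ sums, and a maximal disjoint family of these sets has bounded size. So these vertices lie in boundedly many translates of $Q-Q$, and hence of $Q$. Some product $Q\times(Q+w)$ thus contains $\Omega(n^2)$ edges.

Put $k=2\ell+10$, and fix a large $L$. The longest side of $Q$ tends to infinity. Split all but $o(n)$ elements of $Q$ into $L$-term progressions along this side. A positive fraction of the resulting $L\times L$ blocks of $Q\times(Q+w)$ have edge density bounded below, independently of $L$. Each of them contains a $k\times k$ grid of edges. By the pigeonhole principle, one $k$-term progression in $A$ forms such grids with $\Omega(n)$ disjoint progressions in $A'$.

*Each grid lies on a cubic.* Return to the planar configuration. A grid gives distinct points $p_i,q_j\in P$, $0\le i,j<k$, and distinct blockers $b_0,\dots,b_{2k-2}$, such that $p_i,b_{i+j},q_j$ are collinear. Their $k^2$ lines are distinct. The nine points
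$$p_i,p_{i+1},p_{i+2},\quad q_j,q_{j+1},q_{j+2},\quad b_{i+j+1},b_{i+j+2},b_{i+j+3}$$
are the intersection of the two triples of lines
$$p_iq_{j+1},\ p_{i+1}q_{j+2},\ p_{i+2}q_j\qquad\text{and}\qquad p_{i+1}q_j,\ p_{i+2}q_{j+1},\ p_iq_{j+2}.$$
So Chasles's theorem applies to them.

Take a cubic through $p_0,p_1,p_2,q_0,q_1,q_2,b_1,b_2,b_4$. The case $(i,j)=(0,0)$ adds $b_3$. Suppose that the cubic contains $p_0,\dots,p_r$, $q_0,\dots,q_r$, and $b_1,\dots,b_{r+2}$. The cases $(r-1,0)$, $(0,r-1)$, and $(r-1,1)$ add $p_{r+1}$, $q_{r+1}$, and $b_{r+3}$. By induction, it contains all $p_i$ and $q_j$.

Since $2k>3\ell$, the cubic is not a union of lines. It has an irreducible component of degree two or three containing all but at most $\ell$ of these $2k$ points. For two grids with the same $p_i$, the components share at least $k-2\ell=10$ points. By Bézout's theorem they coincide.

Hence one irreducible conic or cubic contains $\Omega(n)$ points of $P$. Such a curve consists of boundedly many strictly convex arcs and points. So $P$ has $N=\Omega(n)$ points in convex position.

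*Counting blockers.* Give weight $1/j$ to a chord of this convex polygon whose ends are at cyclic distance $j$. Suppose that the shortest chord through a blocker has length $j$. Every other chord through it has its own endpoint among the $j-1$ vertices cut off. So each blocker meets chords of total weight at most $1$.

For fixed $\eta>0$, the chords of length at least $\eta N$ have total weight $(\log(1/(2\eta))+o(1))N$. Only $o(n^2)$ of them have no triple, and these weigh $o(n)$. Therefore
$$K_0n\ge|B|\ge N\log\frac1{2\eta}-o(n).$$
This fails for small $\eta$. ∎

**Corollary 16.** *For all $\ell$ and $\varepsilon>0$ there is an $N_0$ such that, in the visibility graph of any set of $N\ge N_0$ points in the plane, every independent set of size at least $\varepsilon N$ contains more than $\ell$ collinear points.*

*Proof.* Let $P$ be such an independent set. Two points of $P$ that are consecutive in $P$ on their line have a point of the complement between them. Hence the complement blocks $P$. If $P$ has at most $\ell$ points on every line, then $b_\ell(|P|)\le|P|/\varepsilon$. By Theorem 15, this bounds $|P|$, and hence $N$. ∎

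## References

[1] A. Balog and E. Szemerédi. A statistical theorem of set addition. *Combinatorica* 14 (1994), 263–268.

[2] B. Barak, Z. Dvir, A. Wigderson, and A. Yehudayoff. Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes. *Proc. STOC 2011*, 519–528.

[3] É. Bonnet. Large finite point sets have 4 collinear points or a 6-clique. arXiv:2608.19468, 2026.

[4] S. Cambie. Four collinear points or six visible points. arXiv:2609.21035, 2026.

[5] J. Cardinal and U. Hoffmann. Recognition and complexity of point visibility graphs. *Discrete Comput. Geom.* 57 (2017), 164–178.

[6] A. Dumitrescu, J. Pach, and G. Tóth. A note on blocking visibility between points. *Geombinatorics* 19 (2009), 67–73.

[7] G. Elekes and E. Szabó. On triple lines and cubic curves: the orchard problem revisited. arXiv:1302.5777, 2013.

[8] H. Furstenberg and Y. Katznelson. An ergodic Szemerédi theorem for commuting transformations. *J. Analyse Math.* 34 (1978), 275–291.

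[9] B. Green and T. Tao. On sets defining few ordinary lines. *Discrete Comput. Geom.* 50 (2013), 409–468.

[10] J. Kára, A. Pór, and D. R. Wood. On the chromatic number of the visibility graph of a set of points in the plane. *Discrete Comput. Geom.* 34 (2005), 497–506.

[11] R. Kaufman. On Hausdorff dimension of projections. *Mathematika* 15 (1968), 153–155.

[12] A. Kostochka and J. Kratochvíl. Covering and coloring polygon-circle graphs. *Discrete Math.* 163 (1997), 299–305.

[13] P. A. Loeb. Conversion from nonstandard to standard measure spaces and applications in probability theory. *Trans. Amer. Math. Soc.* 211 (1975), 113–122.

[14] J. Matoušek. Blocking visibility for points in general position. *Discrete Comput. Geom.* 42 (2009), 219–223.

[15] J. Pach. Midpoints of segments induced by a point set. *Geombinatorics* 13 (2003), 98–105.

[16] A. Pór and D. R. Wood. On visibility and blockers. *J. Comput. Geom.* 1 (2010), 29–40.

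[17] S. Sarkar. Visibility cliques, cubic containers, and dense orchard cores. arXiv:2605.00918, 2026.

[18] P. Soberón. Blocking codimension-one simplices on the moment curve. arXiv:2608.09829, 2026.

[19] T. Tao and V. Vu. *Additive Combinatorics*. Cambridge University Press, 2006.
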